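\documentclass[a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{ex}[defn]{Example}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{rmk}[defn]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\nov}{\mathsf t}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\qgr}{qgr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Fukaya categories of stable GC four-manifolds]{Fukaya categories of stable generalized complex four-manifolds and the noncommutative projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A stable generalized complex (GC) manifold is symplectic away from its anticanonical divisor. Kirchhoff-Lukat proposed that Lagrangian branes with boundary on this divisor should be objects of a Fukaya category.
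We construct such a category, and a wrapped version, for stable GC four-manifolds which satisfy a grading and a rationality condition. For a simply connected manifold with a relatively minimal stable GC Lefschetz fibration, we prove that the thimbles generate every brane that meets the divisor or is homologically non-trivial. This determines the category for infinitely many manifolds which are neither symplectic nor complex. For a holomorphic Poisson structure on $\C P^2$ which vanishes on a smooth cubic and satisfies the rationality condition, the result is the derived category of the noncommutative plane of a Sklyanin algebra, whose parameters are periods of the Poisson structure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Generalized complex geometry \cite{Hi,Gu} has symplectic and complex geometry as its extreme cases. Each extreme comes with a category of branes: the Fukaya category and the derived category of coherent sheaves. Kapustin \cite{Ka} proposed that the intermediate structures have such categories too, and that a holomorphic Poisson structure should produce a noncommutative variety. Categories have been constructed for GC tori \cite{ACHRW}, and noncommutative coordinate rings have been obtained from branes on toric Poisson varieties \cite{BG}. We know of no earlier Floer-theoretic category for compact GC manifolds whose type changes.

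The natural place to look for one is among the \emph{stable} GC manifolds of Cavalcanti and Gualtieri \cite{CG2}, which are symplectic outside a codimension-two submanifold $D$. Symplectic methods have recently given obstructions to these structures in dimension four \cite{CW}. Kirchhoff-Lukat \cite{KL} introduced \emph{Lagrangian branes with boundary} on $D$ and showed that they occur as thimbles of stable GC Lefschetz fibrations. She asked for a Fukaya category, of wrapped or of Lefschetz type, that contains them, and later developed Floer cohomology for log symplectic surfaces \cite{KL2}.

This paper carries out her programme in dimension four. There are three results.
\begin{enumerate}
\item A graded, rational stable GC four-manifold has a Fukaya category and a wrapped Fukaya category (Theorems \ref{thm:cat} and \ref{thm:wrapped}). The first has a restriction functor and a Serre duality of the same form as those of a complex surface with an anticanonical curve.
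\item For simply connected manifolds with a relatively minimal stable GC Lefschetz fibration, the thimbles generate every brane which meets $D$ or is homologically non-trivial (Theorem \ref{thm:gen}). This applies for instance to $\#3\C P^2$, which is neither symplectic nor complex.
\item For the Poisson plane, the Fukaya category is the derived category of a Sklyanin noncommutative plane, and the wrapped category is that of its affine part (Theorem \ref{thm:plane}).
\end{enumerate}

Generation by thimbles is known for exact Lefschetz fibrations \cite{Se2,GPS2} and for monotone ones \cite{BC}. Our fibrations are not exact, and their fibres are closed tori. Auroux, Katzarkov and Orlov \cite{AKO} obtained noncommutative planes from elliptic fibrations of this kind, working with a category that is \emph{defined} by a basis of vanishing cycles; the algebraic step in Section \ref{sec:plane} is a version of their computation. Collins, Jacob and Lin \cite{CJL} related such fibrations to the complement of a cubic by hyperk\"ahler rotation. Our construction uses the localisation method of Abouzaid and Seidel \cite{AA,GPS1}, and treats boundary intersections as in \cite{Ab}.

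The proof of generation does not compute any count of holomorphic curves in the four-manifold. We cancel two intersection points of a pair of thimbles by a Hamiltonian isotopy, and duality turns the resulting dimension estimate into an exact triangle. It follows that the thimbles generate an orthogonal summand of the category. An indecomposability argument in the style of Bridgeland \cite{Br} then places the other branes in this summand.

\paragraph{\textbf{Summary of the paper.}} Section \ref{sec:basic} fixes the setting and recalls mirror symmetry for the torus. Section \ref{sec:floer} shows that holomorphic curves stay away from $D$, which makes the usual Floer theory available. The categories are constructed in Section \ref{sec:cat}, and generation is proved in Section \ref{sec:gen}. Section \ref{sec:plane} constructs a Lefschetz fibration for the Poisson plane and identifies its categories.

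\section{Basic definitions and preliminary results}\label{sec:basic}
Throughout, $M$ is a compact connected stable GC four-manifold with non-empty connected anticanonical divisor $D$ and elliptic symplectic form $\omega$. We write $U=M\setminus D$. Coefficients lie in the Novikov field $\Lambda$ of series $\sum c_j\nov^{a_j}$ with $c_j\in\C$, $a_j\in\R$ and $a_j\to\infty$. Our Floer-theoretic conventions are those of \cite{Se2}; in particular $\omega(\cdot,X_H)=dH$.

\subsection{The end of a stable generalized complex four-manifold}
The real oriented blow-up of $D$ is log symplectic, with boundary a circle bundle $Z\to D$ \cite[Theorem 6.2]{KL}. By the normal form of \cite{GMP}, $U$ therefore has an end $[0,\infty)\times Z$ on which
\[ \omega=ds\wedge\eta+\beta. \]
Here $s=-\log r$ for a defining function $r$ of the boundary, $\eta$ and $\beta$ are closed forms on $Z$, and $-\eta$ is the radial residue of $\omega$. We fix such an end, and feel free to increase the level at which it starts.

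\begin{defn}
The structure is \emph{rational} if $\eta=dy$ for a fibration $y:Z\to\R/\ell\Z$ with connected fibres. It is \emph{graded} if $c_1(U,\omega)=0$ and a trivialisation of the canonical bundle of $(U,\omega)$ has been chosen.
\end{defn}
We assume both conditions from now on. Rationality is necessary for a brane with boundary in the sense of \cite{KL} to exist, since its boundary is a closed leaf of $\ker\eta$ in the torus $D$ \cite[Corollary 4.3]{KL}.

The fibres $T_y$ of $y$ are symplectic tori, and we put $T=T_0$. The flow of $X_s$ preserves $s$ and increases $y$ at unit speed. It identifies the region $|y|<\ell/2$ of the end with the symplectic product of a half-strip and $T$. A compatible almost complex structure is \emph{split} on a part of the end if it preserves the tangent spaces of the tori and sends $\partial_s$ to $X_s$. The projection $s+iy$ is then holomorphic.

We also allow a B-field: a closed real two-form $B$ on $U$ with $\int_TB=0$, possibly zero. After adding an exact form, $B$ vanishes on the part $|y|<\ell/4$ of the end.

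\subsection{Branes}
\begin{defn}\label{def:brane}
A \emph{brane} is a connected, properly embedded Lagrangian $K\subset U$ which for large $s$ is the cylinder on a closed one-manifold $\partial K\subset T_{y(K)}$, together with
\begin{enumerate}[label=(\roman*)]
\item a grading, a spin structure, and a unitary line bundle whose curvature is prescribed by $B|_K$;
\item a compatible almost complex structure $J_K$, split for large $s$, with no non-constant holomorphic spheres or discs with boundary on $K$.
\end{enumerate}
We call $y(K)$ the \emph{level} of $K$. If $K$ is compact, conditions on its level are void. A brane is \emph{essential} if $\partial K\neq\emptyset$ or $[K]\ne0\in H_2(U;\R)$.
\end{defn}
A curve $u$ is weighted by $\nov^{\int u^*\omega}e^{i\int u^*B}$ times its boundary holonomy. The curvature in (i) is the one which makes this weight homotopy invariant. We will see in Corollary \ref{cor:J} that $J_K$ always exists. The components of $\partial K$ are graded, hence non-contractible in the torus.

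Branes with boundary on $D$, and Lagrangian GC branes transverse to $D$, lift to Lagrangians transverse to $Z$ \cite[Proposition 6.5]{KL}. For large $s$ such a lift is the graph, over a cylinder, of the differential of a function of size $O(e^{-s})$. Cutting off this function makes it cylindrical. The boundary circles can then be slid into $T$ along $X_s$, provided their images there are disjoint. This is how both kinds of submanifold, when graded, give branes in our sense.

\subsection{Curves on the torus}
Let $\F(T)$ be the Fukaya category of $T$, including disjoint unions of circles as direct sums. We use the following form of mirror symmetry.

\begin{thm}\label{thm:torus}\textbf{(\cite{PZ,AS,Ha})}
Grade $T$ by a translation-invariant framing, let $q=\nov^{\omega(T)}$, and let $E_q=\Lambda^*/q^{\Z}$ be the Tate curve. There is a fully faithful $A_\infty$-functor from $\F(T)$ to $D^b\!\operatorname{Coh}(E_q)$ with the following properties.
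\begin{enumerate}[label=(\roman*)]
\item Circles go to shifts of stable sheaves, and rank and degree define an isomorphism $H_1(T)\cong\Z^2$.
\item Suppose that $V_1,V_2,V_3$ go to line bundles $\mathcal L_1,\mathcal L_2,\mathcal L_3$, and that $V_1+V_3-2V_2$ bounds a chain. Then $\mathcal L_1\otimes\mathcal L_3\otimes\mathcal L_2^{-2}\in\operatorname{Pic}^0(E_q)=\Lambda^*/q^\Z$ is the weight of this chain, up to inversion and a factor $\pm1$.
\end{enumerate}
\end{thm}
An object of $D^b\!\operatorname{Coh}(E_q)$ with $\Hom^0=\Lambda$ is a shift of a stable sheaf. Consequently:
\begin{equation}\label{eq:schur}
\text{a non-zero degree-zero map between two such objects of equal rank and degree is invertible.}
\end{equation}
Indeed, their shifts differ by an even number, which must be zero on a curve, and stable sheaves of equal slope satisfy Schur's lemma.

\section{Floer cohomology for branes with boundary}\label{sec:floer}
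In a four-manifold with $c_1=0$, Floer theory for pairs $(K,J_K)$ needs only classical transversality \cite[Section 8c]{Se3}. One uses generic domain-dependent almost complex structures which equal $J_K$ on the boundary component labelled by $K$. Disc bubbles are then excluded by definition, and sphere bubbles occur in codimension two. What remains to be checked in our setting is that curves do not approach $D$.

\begin{lem}\label{lem:conf}\textbf{(Confinement)}
Let $u:S\to U$ be a holomorphic sphere, or a holomorphic disc with boundary punctures and Lagrangian boundary conditions $K_z$ which may depend on $z\in\partial S$. Let $I$ be an open interval. Assume that the almost complex structures are split over $s\in I$ and that the punctures converge to points below $I$. For $c\in I$, assume that $y$ has a real lift on $K_z\cap\{s\ge c\}$, continuous in $z$, which on $K_z\cap\{s=c\}$ is a constant that does not increase along $\partial S$. Then $s\circ u$ is constant or misses $I$.
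\end{lem}
\begin{proof}
Otherwise $s\circ u$ attains a value $c\in I$ which is regular for it and for its restriction to $\partial S$. The surface $S'=\{s\circ u\ge c\}$ is compact, so $\int_{\partial S'}u^*dy=0$. The parts of $\partial S'$ in $\partial S$ contribute at most zero, by hypothesis. Along the level set, the outward normal $n$ satisfies $u^*dy(jn)=u^*ds(n)<0$. The level set thus contributes a strictly negative amount, a contradiction.
\end{proof}

\begin{cor}\label{cor:J}
Every graded Lagrangian which is cylindrical for $s\ge s_0$ admits a structure $J_K$ as in Definition \ref{def:brane} which is split for $s\geq s_0$. Altering $J_K$ above any larger value of $s$ creates no discs or spheres.
\end{cor}
\begin{proof}
The manifold $Z$ is aspherical and the components of $\partial K$ are $\pi_1$-injective in it. So discs and spheres contained in the end have area zero. By Lemma \ref{lem:conf} the non-constant ones lie in $\{s\le s_0\}$, where we may take $J_K$ generic. Simple discs have expected dimension $-1$ and simple spheres $-2$. A non-constant disc would give rise to a simple one \cite{Lz}.
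\end{proof}

By an \emph{isotopy} of branes we mean a Hamiltonian isotopy through cylindrical Lagrangians which carries along all the data, with $J_K$ readjusted at infinity.

\begin{prop}\label{prop:HF}
Branes of distinct levels have finite-dimensional Floer cohomology groups $HF^*(K,K')$, with associative products, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item There is a perfect pairing between $HF^*(K,K')$ and $HF^{2-*}(K',K)$, for which the product is cyclically symmetric up to sign.
\item The groups are invariant under isotopies during which the two levels remain distinct.
\item An isotopy from $K_0$ to $K_1$ whose level rises monotonically by a total amount in $(0,\ell)$ defines a \emph{continuation element} in $HF^0(K_1,K_0)$. If the level never equals $y(K')$, multiplication by this element gives isomorphisms
\[HF(K_0,K')\to HF(K_1,K'),\qquad HF(K',K_1)\to HF(K',K_0).\]
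\item In the situation of (iii), $\dim HF^0(K_1,K_0)\le1$. If $K_0$ is a disc, $HF^*(K_1,K_0)=\Lambda$.
\end{enumerate}
\end{prop}
\begin{proof}
Lemma \ref{lem:conf} confines all polygons to a compact set, so the usual construction gives the groups, the products and (i). It also gives invariance under compactly supported isotopies.

Any isotopy in (ii) is homotopic to a compactly supported one followed by one supported in $\{s>c\}$. Here $c$ lies beyond all intersections with $K'$, and a slow cut-off ensures that no new intersections arise. Apply Lemma \ref{lem:conf} just below $c$. It shows that continuation strips for the second isotopy never reach the region where the boundary moves, so their count is the identity. This proves (ii).

The continuation element counts discs with one output whose boundary condition moves from $K_1$ to $K_0$. The level falls along the boundary, so Lemma \ref{lem:conf} applies. Gluing identifies multiplication by this element with the continuation map. The homotopy used for (ii) keeps the level monotone, so this map is the isomorphism just constructed.

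For (iv), use (ii) to replace $K_1$ by a small push-off of $K_0$, generated by a Morse function which equals $s$ at infinity and has just one local minimum. On a disc it need have no other critical point.
\end{proof}

\section{The Fukaya category of a stable generalized complex four-manifold}\label{sec:cat}
Choose $\psi(s)$ with $\psi'=0$ near $s=0$ and $\psi'=1$ for $s\ge\frac12$. For a brane $K$, let $K^-$ be its image under the time $-\ell$ flow of $\psi$. It is obtained by wrapping the end of $K$ once around $D$.

Fix a countable set $\mathfrak B$ of branes of level zero, closed under $K\mapsto K^-$, such that each $K$ is cylindrical and each $J_K$ is split for $s\ge1$. Any further brane of level zero can be included after moving the start of the end.

\begin{thm}\label{thm:cat}\textbf{(The Fukaya category)}
There is an $A_\infty$-category $\F(M)$ with objects $\mathfrak B$, in which $\Hom^*(K,K')$ is the Floer cohomology obtained by raising the level of $K$ slightly. The assignment $K\mapsto\partial K$ extends to an $A_\infty$-functor $\partial:\F(M)\to\F(T)$. Let $\Hom_c$ be the cohomology of the shifted cone of $\partial$ on morphism complexes, so that for twisted complexes $X,Y$ there is an exact sequence
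\begin{equation}\label{eq:les}
\dots\to\Hom^*_c(X,Y)\to\Hom^*(X,Y)\to\Hom^*(\partial X,\partial Y)\to\cdots.
\end{equation}
Then for each $K\in\mathfrak B$ there are isomorphisms, natural in the twisted complex $X$,
\begin{equation}\label{eq:dual}
\Hom^{2-*}(X,K)^\vee\;\cong\;\Hom_c^*(K,X)\;\cong\;\Hom^*(K^-,X).
\end{equation}
The second is composition with an element $c_K\in\Hom^0_c(K,K^-)$.
\end{thm}
We write $D\F(M)$ for the triangulated category of twisted complexes. For sheaves on a complex surface with anticanonical curve $D$, the formulae \eqref{eq:les} and \eqref{eq:dual} hold with $\partial K=K|_D$ and $K^-=K(D)$.

To prove the theorem we arrange that all ends cross in one torus. List the members of $\mathfrak B$ in a sequence in which each occurs infinitely often. Choose small numbers $0<a_1<a_2<\cdots$. Let $h(s)$ equal $s-3$ on $[2,4]$, be positive for $s>4$, and be eventually constant. Move the $i$-th brane by a small isotopy to a \emph{copy} $K^i$ with
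\[ K^i\cap\{s\ge2\}=\{y=a_ih(s)\}\times\partial K^i. \]
For generic choices the copies are pairwise transverse and have no triple points. By Corollary \ref{cor:J} we may take all almost complex structures to be split for $s\geq2$. An intersection point of two copies is either \emph{interior}, with $s<2$, or lies in the torus over $*=(3,0)$.

Let $\mathcal O$ be the directed $A_\infty$-category whose morphism complex from $K^i$ to $K^j$ is $CF(K^i,K^j)$ if $i>j$, is $\Lambda$ if $i=j$, and vanishes otherwise.

\begin{lem}\label{lem:restrict}
The interior points span an $A_\infty$-ideal $CF_{\rm int}$ of $\mathcal O$. The quotient is the directed subcategory of $\F(T)$ on the curves $\partial K^i$. Continuation elements between copies of one brane map to isomorphisms in $\F(T)$.
\end{lem}
\begin{proof}
Let $u$ be a polygon with boundary on $K^{i_0},\dots,K^{i_d}$, where $i_0>\dots>i_d$, and suppose that it does not lie in the torus over $*$. The map $v=(s+iy)\circ u$ on $u^{-1}\{s>2\}$ is holomorphic. It is non-constant on every component, since a component on which it is constant is both open and closed. Over the complement of the graphs $y=a_{i_m}h(s)$ it is proper. Since its image is bounded, it misses every unbounded component of this complement. In particular it misses the component $W$ which contains $y=\ell/2$.

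If the output lay over $*$, then near the output $v$ would cover a sector starting on a ray of slope $a_{i_0}$ and running counterclockwise. As $a_{i_0}$ is the largest slope, such a sector enters $W$. So every polygon with output over $*$ lies in that torus, which proves the first assertion.

For a polygon in the torus, the linearised operator is the sum of the operator in $T$ and a Cauchy--Riemann operator on the trivial line bundle. All corners of the latter have degree zero, so it has index zero. The sector argument shows that its kernel vanishes. It is therefore invertible for all decreasing choices of slopes, which form a convex set. Hence regularity and orientations agree with those in $T$. Every other polygon meets $\{s<2\}$ and is regular for generic data.

The same argument applies to the discs defining continuation elements, if we use isotopies over $y=ah(s)$ with $a$ monotone. So these elements map to the continuation elements of $T$, which are invertible.
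\end{proof}

Let $\check K^i$ be obtained from $K^i$ by flattening its graph just after $s=2$, so that it stays below $y=-a_j$ for all $j<i$. Its level is slightly negative, and it meets such a copy $K^j$ precisely in the interior points of $K^i\cap K^j$.

\begin{lem}\label{lem:int}
For $i>j>l$ we have $CF_{\rm int}(K^i,K^j)=CF(\check K^i,K^j)$, compatibly with multiplication by $CF(K^j,K^l)$.
\end{lem}
\begin{proof}
It suffices to show that, for the strips and triangles counted on either side, the boundary arc on $K^i$ or $\check K^i$ stays in $\{s\le2\}$. Otherwise $v$ would cover a region adjacent to the corresponding graph. For $\check K^i$ both adjacent regions are unbounded, so this is impossible.

For $K^i$ the only bounded adjacent region is the thin sector to the left of $*$ between the lines $i$ and $j$. If $v$ covers it, there is a point of the closed disc mapping to $*$ near which $v$ takes values in this sector. This is an interior point, a smooth boundary point, or the corner between $K^j$ and $K^l$. Near it, $v$ covers respectively a disc, a half-disc, or a sector bounded by the lines $j$ and $l$ and containing a ray of the line $i$. Each of these meets $W$, which is impossible.
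\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cat}]
Define $\F(M)$ by localising $\mathcal O$ at the continuation elements between copies of the same brane; these copies become isomorphic. We use the following property of localisation \cite[Section 3.1]{GPS1}. If $X\leftarrow X_1\leftarrow X_2\leftarrow\cdots$ consists of inverted morphisms and $\varinjlim H\mathcal O(X_m,\cdot)$ sends all inverted morphisms to isomorphisms, then this limit computes the morphisms from $X$ in the localisation. By Proposition \ref{prop:HF}(iii), this applies to successive copies of a brane. It gives $\Hom(K^i,K^j)=HF(K^i,K^j)$ for $i>j$.

By Lemma \ref{lem:restrict} the functor $\mathcal O\to\F(T)$ descends to $\F(M)$. The five lemma and Lemma \ref{lem:int} give
\[\Hom_c(K^i,K^j)=HF(\check K^i,K^j)\qquad(i>j),\]
compatibly with composition in the second variable.

By Proposition \ref{prop:HF}(i) and (iv), $\Hom^2_c(K,K)$ has dimension at most one. Embed it in $\Lambda$. Composition then defines a pairing
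\[\Hom^{2-*}(X,K)\otimes\Hom_c^*(K,X)\to\Lambda.\]
Suppose first that $X$ is a brane. Take copies $K^i,K^l$ of $K$ and a copy $K^j$ of $X$ with $i>j>l$. Up to a scalar, the embedding is evaluation on the continuation element in $HF^0(K^l,\check K^i)$. By cyclic symmetry, our pairing is obtained from that of Proposition \ref{prop:HF}(i) by applying the continuation map $HF(K^j,K^l)\to HF(K^j,\check K^i)$. The level $a_j$ is not crossed, so the pairing is perfect.

Next take a copy $K^i$ of $K$, a copy $K^j$ of $K^-$ and a copy $K^l$ of $X$, with $i>j>l$. Unwrapping is an isotopy from $K^j$ to $\check K^i$ whose level rises from $y(K^j)$ to slightly less than $\ell$, without crossing $y(K^l)$. Its continuation element lies in $HF^0(\check K^i,K^j)=\Hom^0_c(K,K^-)$, and we call it $c_K$. This space has dimension at most one, so $c_K$ is independent of the copies up to a scalar. Composition with it is an isomorphism by Proposition \ref{prop:HF}(iii).

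Both maps are natural transformations of cohomological functors of $X$. By the five lemma they are isomorphisms for all twisted complexes.
\end{proof}

\subsection{The wrapped category}
Let $w_K:K\to K^-$ be the image of $c_K$ under \eqref{eq:les}, and let $C_K$ be its cone.

\begin{defn}
The \emph{wrapped Fukaya category} $D\mathcal W(M)$ is the Verdier quotient of $D\F(M)$ by the thick subcategory generated by the objects $C_K$.
\end{defn}

\begin{thm}\label{thm:wrapped}\textbf{(Wrapped Floer cohomology)}
Let $K^{(m)}$ denote $K$ wrapped $m$ times. Then
\[\Hom_{D\mathcal W(M)}(X,K)=\varinjlim_m\Hom(X,K^{(m)}),\]
where the limit is taken along the maps $w$.
\end{thm}
\begin{proof}
A cocycle representing $c_K$ gives a quasi-isomorphism between the $A_\infty$-modules underlying $\Hom(K^-,\cdot)$ and $\Hom_c(K,\cdot)$. Taking cones, we obtain an isomorphism of modules
\begin{equation}\label{eq:adj}
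\Hom^{*+1}(C_K,\cdot)\cong\Hom^*(\partial K,\partial\,\cdot).
\end{equation}
Every $w$ satisfies $\partial w=0$ by \eqref{eq:les}. Thus the limit in the statement vanishes when $X$ is one of the cones, and hence on the thick subcategory they generate. Since the transition maps have their cones in this subcategory, the limit computes morphisms in the quotient.
\end{proof}

\section{Lefschetz thimbles generate the Fukaya category}\label{sec:gen}
\begin{defn}\label{def:lef}
A \emph{compatible Lefschetz fibration} on $M$ is a proper Lefschetz fibration $\pi:U\to\R^2$, with distinct critical values, such that
\begin{enumerate}[label=(\roman*)]
\item $\omega$ is positive on the fibres and tames the complex structure of a Lefschetz chart at each critical point;
\item $\pi=(s,y)$ on the end, the half-cylinder being identified with the exterior of a disc;
\item $\pi$ is relatively minimal, i.e.\ no vanishing cycle is contractible.
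\end{enumerate}
\end{defn}

\begin{rmk}\label{rmk:straight}
The thimbles of \cite[Section 10]{KL} live in stable GC Lefschetz fibrations (see also \cite{CK}) whose fibres in $D$ are the leaves of the radial residue. Over the disc, such a fibration has the form $(s+b,y)+O(e^{-s})$ on the end, for some $b\in C^\infty(Z)$. We can cut off $b$ and the error term slowly and far out. The fibres stay close to graphs over the tori $T_y$ in the $s$-direction, so they stay symplectic. Thus (ii) can be arranged for every choice of end.
\end{rmk}

By (iii), the translation-invariant framing of $T$ extends to a grading of $U$, which we use. A vanishing path which is eventually a ray $y=\text{const}$ defines a thimble. This is a Lagrangian disc, and becomes a brane once we choose its auxiliary data. A \emph{basis} is a system of disjoint vanishing paths $\gamma_1,\dots,\gamma_n$, one for each critical value, whose levels are close to zero and increasing. We regard its thimbles $L_i$ as objects by moving their levels to zero, and put $V_i=\partial L_i$. Note that $n=\chi(M)$. We assume that $\mathfrak B$ contains a thimble for every isotopy class of vanishing paths.

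\begin{thm}\label{thm:gen}\textbf{(Generation by thimbles)}
Let $M$ be simply connected and carry a compatible Lefschetz fibration. Then every essential brane is isomorphic in $D\F(M)$ to a twisted complex on $L_1,\dots,L_n$. If $\mathfrak B$ consists of essential branes, $(L_1,\dots,L_n)$ is a full exceptional collection, and $D\F(M)$ is the derived category of the directed subcategory of $\F(T)$ on $V_1,\dots,V_n$.
\end{thm}
In particular $D\F(M)$ is then smooth and proper and does not depend on $\mathfrak B$, and the thimbles also generate $D\mathcal W(M)$.

The proof needs three lemmas. We first record what follows from counting intersection points. We have $\Hom(L_i,L_i)=\Lambda$, and $\Hom(L_j,L_i)=0$ for $j>i$. By \eqref{eq:les} and \eqref{eq:dual},
\begin{equation}\label{eq:directed}
\partial:\Hom(L_i,L_j)\to\Hom(V_i,V_j)\quad\text{is an isomorphism for } i<j.
\end{equation}

Consider two adjacent paths, called $\gamma_1,\gamma_2$ for simplicity, starting at $p_1,p_2$. A \emph{Hurwitz move} replaces them by $\gamma',\gamma_1$, where $\gamma'$ starts at $p_2$ and runs along the other side of $\gamma_1$. Let $L'$ be its thimble. It is disjoint from $L_1$, and meets $L_2$ only in the critical point, transversely. For a suitable grading,
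\[\Hom(L_1,L')=0,\qquad\Hom(L_2,L')=\Lambda e,\quad\deg e=0.\]
The Euler characteristic $\chi(K,K')$ of $\Hom(K,K')$ is an intersection number, so it is a bilinear form on $H_2(U,T)$. Put $\chi_{12}=\chi(L_1,L_2)$ and $k=|\chi_{12}|=|V_1\cdot V_2|$. The class $[L']$ is a combination of $[L_1]$ and $[L_2]$, and the two groups above determine the coefficients:
\begin{equation}\label{eq:class}
[L']=[L_2]-\chi_{12}[L_1],\qquad\text{hence}\qquad\chi(L',L_2)=1-k^2.
\end{equation}
We call the move and its inverse \emph{transverse} if $k\ne0$.

\begin{lem}\label{lem:cancel}\textbf{(Cancellation)}
For a transverse move, $\dim\Hom(L',L_2)\le k^2-1$.
\end{lem}
\begin{proof}
By Proposition \ref{prop:HF}(ii), it suffices to isotope the two discs, with $L'$ at the higher level, so that they meet transversely in $k^2-1$ points. Every isotopy through cylindrical Lagrangian discs is Hamiltonian.

\emph{Step 1: changing the symplectic form.} Choose a closed disc $N$ in the base which contains $p_1,p_2$ and no other critical value, such that the three paths leave $N$ side by side and are parallel afterwards. Let $\omega'$ be any symplectic form near $\pi^{-1}(N)$ which satisfies Definition \ref{def:lef}(i) for the same charts and has the same fibre area as $\omega$. Since $k\neq0$, the fibre spans $H_2(\pi^{-1}(N);\R)$, so $\omega'-\omega=d\alpha$. Consider
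\[\omega+\lambda\,d(\kappa\alpha)+\pi^*\nu,\qquad\lambda\in[0,1],\]
where $\kappa$ is a cut-off function on the base equal to one near $N$, and $\nu\ge0$ is a compactly supported two-form. These forms are positive on the fibres and tame near the critical points. They are therefore symplectic once $\nu$ is large on the support of $\kappa$.

Increase $\nu$, then increase $\lambda$, then decrease $\nu$ to zero over $N$. This joins $\omega$ to a form which equals $\omega'$ over $N$. A primitive of $\nu$ can be taken to be a constant multiple of $dy$ at infinity, so Moser's isotopy exists and is a translation in $s$ there. It turns the thimbles of this family into isotopies of cylindrical Lagrangian discs. We may thus work with any convenient $\omega'$ over $N$.

\emph{Step 2: the model.} Write $T=\R/\Z\times\R/a\Z$ with Darboux coordinates $(x,\mu)$. Let $V_1=\{\mu=a/2\}$, let $V_2$ be a straight line through the origin, and let $A=\{|\mu-a/2|<a/4\}$. Take $N=[-1,u_1]\times[-1,1]$ with coordinates $(u,v)$, where $u_1$ is large, $p_2=(0,0)$ and $p_1=(2,0)$. For small $\epsilon>0$ put $\Delta=\{|u-2|<\frac12,\ |v|<\epsilon\}$.

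Inserting a suitably rescaled copy of the standard model of a critical point \cite[Section 1.2]{Se1}, we obtain a form $\omega'$ with these properties:
\begin{itemize}
\item Over $u\ge1$ and outside $A\times\Delta$, it is locally the product of the forms on $T$ and on the $(u,v)$-plane. The vanishing cycle of $p_2$ at $(1,0)$ is $V_2$.
\item The monodromy around $\Delta$ is $(x,\mu)\mapsto(x\pm\rho(\mu),\mu)$. Here $\rho$ rises monotonically from $0$ to $1$ across $A$, and $\rho(\mu)+\rho(a-\mu)=1$.
\item Over $u\le\frac32$, and outside $A$, the model does not depend on $\epsilon$.
\end{itemize}
Let $I\subset V_2\setminus A$ be a short arc around the origin. Let $\Sigma$ be the union of the thimble over $[0,\frac32]\times\{0\}$ and the strip $[\frac32,u_1]\times\{0\}\times I$. Fix a Weinstein neighbourhood of $\Sigma$ which is the linear product chart over $u\geq1$. The function $u$ on $\Sigma$ has one critical point, a non-degenerate minimum at the Lefschetz point $e$.

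\emph{Step 3: a position with $k^2+1$ intersections.} The function
\[G(\mu)=\int_0^\mu\bigl(m/a-\rho(m)\bigr)\,dm\]
is smooth on $\R/a\Z$, is bounded by $a$, and equals $\mu^2/2a$ near zero. Let $\theta(u)$ rise from $0$ to $1$ on an interval $[3,u_0]$, with $a|\theta'|<1$. Choose $F(u)$ which equals $u$ for $u\le u_0$, has a single critical point, a non-degenerate maximum $u_*>u_0$, and satisfies $F(u_1)<0$.

Let $L^\pm$ be the graph of $\pm\epsilon\,dF$ over $u\le\frac32$, continued by parallel transport along $v=\pm\epsilon F'(u)$ and then along disjoint paths to infinity. Cutting off $dF$ near $u\leq 1$ shows that these discs are isotopic to the thimbles $L_2$ and $L'$, in some order. Their paths cross once, at $u_*$, so $L'$ has the higher level.

Beyond $\Delta$, the fibre of $L^+$ is that of $L^-$ sheared by $\pm\rho$. Apply the time-one flow of $\pm\epsilon\,\theta(u)G(\mu)$ to $L^+$, and again continue by parallel transport. Choose the sign so that for $u\ge u_0$ the function $\rho$ is replaced by
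\[\rho+\epsilon G'=(1-\epsilon)\rho+\epsilon\mu/a.\]
The flow changes $v$ by less than $\epsilon$, so it creates no intersections over $u\le u_0$. The new shear is strictly monotone. Hence over $u_*$ the two curves meet transversely, always with the same sign, and so in exactly $k^2$ points. The only other intersection is $e$.

\emph{Step 4: cancelling two points.} Over $\Sigma$, the difference of the two graphs is $\epsilon\,df$, where
\[f=2F(u)\pm\theta(u)\mu^2/2a\]
does not depend on $\epsilon$. The critical points of $f$ are the minimum $e$ and the point $x_*$ with $u=u_*$, $\mu=0$. If $x_*$ were a maximum, all $k^2+1$ intersections would have the same sign, contradicting \eqref{eq:class}. So $x_*$ is a saddle, whose descending curve runs along $\mu=0$. One branch ends at $e$, and the other descends below $f(e)=0$ inside $\Sigma$.

In this situation Morse's cancellation theorem, in the local form of \cite{La}, gives a function $\tilde f$ without critical points which equals $f$ outside a small neighbourhood of a compact arc of that curve. Replace the part of $L^+$ over $\Sigma$ by the graph of $\epsilon\,d(\tilde f-F)$. For small $\epsilon$ this is an isotopy of embedded discs, and it removes precisely $e$ and $x_*$.
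\end{proof}

\begin{lem}\label{lem:mut}\textbf{(Mutation)}
For a transverse move, and any choices of the three thimbles and their auxiliary data, there is an exact triangle
\[\Hom(L_1,L_2)\otimes L_1\to L_2\xrightarrow{\,e\,}L'.\]
\end{lem}
\begin{proof}
By \eqref{eq:class}, the curves $V_2$ and $\partial L'$ have intersection number $\pm k^2$. So $\dim\Hom(V_2,\partial L')=k^2$. If $\partial e=0$, then \eqref{eq:dual} and \eqref{eq:les} give
\[\dim\Hom(L',L_2)=\dim\Hom_c(L_2,L')=k^2+1,\]
contrary to Lemma \ref{lem:cancel}. Thus $\partial e\ne0$.

Let $P$ be the cone of the evaluation map $\Hom(L_1,L_2)\otimes L_1\to L_2$. Since $\Hom(L_1,L')=0$, the morphism $e$ extends to $\tilde e:P\to L'$. We have $\Hom(L_1,P)=0$, and $\Hom(L_2,P)=\Lambda$ is mapped onto $\Lambda e$. Hence the cone $R$ of $\tilde e$ satisfies $\Hom(L_1,R)=\Hom(L_2,R)=0$.

By \eqref{eq:directed}, $\partial P$ is the image of $V_2$ under the spherical twist along $V_1$, which is an autoequivalence \cite{ST}. So $\Hom^0(\partial P,\partial P)=\Lambda$. By \eqref{eq:class}, $\partial P$ has the same rank and degree as $\partial L'$. As $\partial\tilde e\neq0$, \eqref{eq:schur} shows that $\partial R=0$.

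Now \eqref{eq:les} and \eqref{eq:dual} give $\Hom(R,L_1)=\Hom(R,L_2)=0$. The connecting map $R\to P[1]$ therefore vanishes, and $L'\cong P\oplus R$. Since $\Hom(L',L')=\Lambda$ and $P\neq0$, we have $R=0$.
\end{proof}

\begin{lem}\label{lem:braid}
If the vanishing cycles are not all parallel, every Hurwitz move is a composite of transverse moves.
\end{lem}
\begin{proof}
Consider a move between two parallel cycles $V,V'$. Bring the nearest non-parallel cycle next to this pair. The moves required are transverse, and they commute with the given one because they involve other positions. Suppose that this cycle arrives on the left; the other case is symmetric.

Let $\sigma_1,\sigma_2$ be the two moves on these three positions, so that the given move is $\sigma_2$. The braid relation expresses it as the sequence
\[\sigma_1^{-1},\ \sigma_2,\ \sigma_1,\ \sigma_2,\ \sigma_1^{-1}.\]
The first step is transverse and produces a triple $(V,W,V')$ with $m=W\cdot V\neq0$. The next three steps involve pairs with intersection numbers $\pm m$, $\pm m^2$ and $\pm m$. The last step involves the first two cycles of the final triple, whose intersection number is again $\pm m$.
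\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
The group $H_1(M)=0$ is the quotient of $H_1(T)$ by the vanishing cycles and the meridian of $D$. So $n\geq1$. The total monodromy fixes the meridian. If all vanishing cycles were parallel, the meridian would be parallel to them too, and $H_1(M)$ would be infinite. Hence Lemma \ref{lem:braid} applies.

Let $\mathcal A$ be the triangulated subcategory generated by $L_1,\dots,L_n$. Hurwitz moves act transitively on isotopy classes of bases. By Lemmas \ref{lem:mut} and \ref{lem:braid}, every basis is thus represented by thimbles in $\mathcal A$. Every vanishing path belongs to a basis in which it has a non-parallel neighbour. It is then the new path of some transverse move, so Lemma \ref{lem:mut} shows that its thimble lies in $\mathcal A$ for \emph{every} choice of auxiliary data. In particular $L_i^-\in\mathcal A$, because wrapping preserves $\omega$ and the fibration and so takes thimbles to thimbles.

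Let $K$ be a brane. Since $\mathcal A$ is generated by an exceptional collection and all morphism spaces are finite-dimensional, there is an exact triangle
\[P\to K\to R,\qquad P\in\mathcal A,\quad\Hom(\mathcal A,R)=0.\]
By \eqref{eq:dual},
\[\Hom^{2-*}(R,L_i)^\vee\cong\Hom^*_c(L_i,R)\cong\Hom^*(L_i^-,R)=0.\]
Hence $K\cong P\oplus R$. As $\dim\Hom^0(K,K)\le1$, one summand vanishes.

Suppose that $P=0$. Then $\Hom(L_i,K)$ and $\Hom_c(L_i,K)$ vanish for all $i$, and so does $\Hom(V_i,\partial K)$. Any component of $\partial K$ has non-zero intersection number with some $V_i$, so $\partial K=\emptyset$. The form $\chi$ is unitriangular in the basis $[L_i]$ of $H_2(U,T)$. Thus $[K]$ vanishes in this group and is a multiple of $[T]$. Since $K$ has area zero, $[K]=0$. So if $K$ is essential, then $R=0$ and $K\in\mathcal A$. The description of $\mathcal A$ in terms of the $V_i$ follows from \eqref{eq:directed}.
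\end{proof}

\begin{ex}
By \cite{BCK}, the manifolds $\#(2m+1)\C P^2\#\,l\,\overline{\C P^2}$ and $\#(2m+1)(S^2\times S^2)$ have boundary Lefschetz fibrations over the disc with co-orientable $D$. Performing all blow-ups on $D$, we may assume that no vanishing cycle is contractible. Give $U$ a Gompf--Thurston symplectic form which is flat, with linear monodromy, near infinity. By \cite[Theorem 6.4]{KL} it defines a stable GC structure, and Theorem \ref{thm:gen} applies.

For $m\ge1$ these manifolds are neither symplectic nor complex \cite{CG1}. Each has a Fukaya category with a full exceptional collection of length $\chi(M)$, described by that many stable sheaves on an elliptic curve.
\end{ex}

\section{Example: the projective plane}\label{sec:plane}
Consider a holomorphic Poisson structure on $\C P^2$ vanishing on a smooth cubic $D$. Its inverse is a logarithmic form $\Omega=B+i\omega$, whose residue $\varrho$ is a holomorphic one-form on $D$. The associated stable GC structure has $\eta=-\Im\varrho$. It is rational precisely when the period lattice of $\varrho$ can be written as
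\[\Z w_1+\Z w_2,\qquad w_1\in\R_{>0},\quad\Im w_2>0.\]
This can always be achieved by multiplying the Poisson structure by a phase, and we assume it.

The group $H_2(U)$ consists of the tubes over cycles in $D$. The tube over a cycle of period $w$ has $\int\Omega=2\pi iw$. In particular $T$ is the tube with period $w_1$, and $\int_TB=0$. The weights of the two basic tubes are
\[q=\nov^{2\pi w_1},\qquad\delta=\nov^{2\pi\Re w_2}e^{-2\pi i\Im w_2}.\]

We recall the algebraic side \cite{ATV,AV,BP}. Let $\mathcal M$ be a line bundle of degree three on $E_q$, and let $\sigma$ be a translation, taken to be the identity if $\sigma^*\mathcal M\cong\mathcal M$. The \emph{Sklyanin algebra} $S$ is generated by $H^0(\mathcal M)$, with relations the kernel of
\begin{equation}\label{eq:mult}
H^0(\mathcal M)\otimes H^0(\sigma^*\mathcal M)\to H^0(\mathcal M\otimes\sigma^*\mathcal M).
\end{equation}
The noncommutative plane is the category $\qgr S$ of finitely generated graded modules modulo finite-dimensional ones. The objects $S,S(1),S(2)$ form a full strong exceptional collection in $D^b(\qgr S)$, with composition \eqref{eq:mult}. There is a central cubic element $g$ with $\qgr(S/gS)\simeq\operatorname{Coh}(E_q)$.

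\begin{thm}\label{thm:plane}\textbf{(Branes in the Poisson plane)}
The categories of essential branes satisfy
\[D\F(\C P^2)\simeq D^b(\qgr S),\qquad D\mathcal W(\C P^2)\simeq D^b\bigl(\operatorname{mod}S[g^{-1}]_0\bigr),\]
where $S$ is the Sklyanin algebra of $E_q$ and a translation $\sigma$ with $\sigma^3=\pm\delta$ in $\Lambda^*/q^\Z$.
\end{thm}
The sign comes from Theorem \ref{thm:torus}(ii), and we do not determine it. To apply Theorem \ref{thm:gen}, we need a fibration which is compatible with this particular form $\omega$.

\begin{prop}\label{prop:fib}
This stable GC structure has a compatible Lefschetz fibration with three critical points.
\end{prop}
\begin{proof}
\emph{Reduction to a cubic close to a triangle.} Consider the family of structures with lattices $\Z w_1+\Z(\Re w_2+i\lambda\Im w_2)$, $\lambda\ge1$. The class of $\omega$ on $U$ is constant, and the class of $\eta$ is multiplied by $\lambda$. Replacing $s$ by $\lambda s$ in the end makes the latter constant too. The real oriented blow-ups then form a family of log symplectic manifolds with constant logarithmic cohomology class. They are isomorphic by the logarithmic Moser theorem \cite{GMP}. By Remark \ref{rmk:straight}, we may thus take $\Im w_2$ as large as we like.

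We can then write, in the chart $z_0=1$,
\[\Omega=C\,\frac{dz_1\wedge dz_2}{f},\qquad f=z_0z_1z_2-\epsilon(z_0^3+z_1^3+z_2^3),\]
with $\epsilon\in\C^*$ small. The cycle which vanishes as $\epsilon\to0$ has period $w_1$. So $C=\pm\frac{iw_1}{2\pi}(1+o(1))$ is almost imaginary.

\emph{The map.} We use a variant of the torus fibrations of \cite{Au}. With $\zeta=e^{2\pi i/3}$, put
\[\vartheta=\arg\bigl(|z_0|^2+\zeta|z_1|^2+\zeta^2|z_2|^2\bigr),\qquad n=\log\frac{|f|^2}{\|z\|^6}.\]
The function $\vartheta$ is smooth away from the Clifford torus. Writing $\nabla f=\partial f-3f\,\partial\log\|z\|^2$, we find
\[\omega\wedge d\vartheta\wedge dn=\frac{\Im(C\overline\Theta)}{|f|^2}\,dz_1\wedge dz_2\wedge d\bar z_1\wedge d\bar z_2,\qquad\Theta=\vartheta_{z_1}\nabla_{z_2}f-\vartheta_{z_2}\nabla_{z_1}f.\]
So $(\vartheta,n)$ is a submersion with symplectic fibres wherever $\Theta$ is non-zero and almost real. By cyclic symmetry it suffices to check this where $|z_1|,|z_2|\le1$.

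Let $R^2=|z_1|^2+|z_2|^2$. We have $\vartheta=\frac{\sqrt3}2(|z_1|^2-|z_2|^2)+O(R^4)$ and $\nabla_{z_1}f=z_2+O(|\epsilon|R+R^3)$, and similarly for $\nabla_{z_2}f$. Hence
\[\Theta=\tfrac{\sqrt3}2R^2\bigl(1+O(R^2+|\epsilon|)\bigr).\]
This settles a punctured ball whose radius does not depend on $\epsilon$.

For $\epsilon=0$, $\Theta$ is the Jacobian of $(\vartheta,n)$ with respect to $(\log|z_1|^2,\log|z_2|^2)$, so it is real. On the moment triangle, $\vartheta$ is the polar angle about the barycentre, and $n$ is strictly concave with its maximum there. So $\Theta\neq0$ over the interior minus the barycentre. Over the open edge $z_2=0$ we have $\Theta=\partial\vartheta/\partial\log|z_1|^2\neq0$, and similarly for $z_1=0$. By compactness, the condition holds for small $\epsilon$ outside the balls and a neighbourhood of the Clifford torus. Near this torus we replace $f$ by $z_0z_1z_2$ in the definition of $n$, using a cut-off. This is a $C^1$-small change, after which the map extends over the torus as the moment map.

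\emph{The critical points.} These are the three coordinate points. At the origin, rotate $z_1$ by the phase of $\epsilon$. After an affine change of the target, the map is
\[\bigl(|z_1|^2-|z_2|^2,\ 2\Re(z_1z_2)+3|\epsilon|R^2\bigr)+O(R^3).\]
Cut off the terms $3|\epsilon|R^2$ and $O(R^3)$ in a very small ball. This changes the derivative by $O(|\epsilon|R)$, so the fibres remain symplectic. What is left is the complex Morse function $\xi_1\xi_2$, where $\xi_1=z_1+i\bar z_2$ and $\xi_2=\bar z_1+iz_2$. The K\"ahler form of these coordinates is $2\Re(dz_1\wedge dz_2)$, and $\omega$ at the origin is close to a real multiple of it. So $\omega$ tames this complex structure or its conjugate. The vanishing cycles are non-contractible, since $\C P^2$ has no class of square $-1$.

\emph{The end.} Along $D$, the inequality $\Im(C\overline\Theta)\ne0$ says that $d\vartheta\wedge\Re\varrho\neq0$. The fibres of $\vartheta|_D$ are circles in the class with period $w_1$. So $d\vartheta$ is cohomologous on $D$ to $\pm\frac{2\pi}{\ell}dy$, and every convex combination of the two is transverse to $\Re\varrho$. We may therefore interpolate from $\vartheta$ to $\pm2\pi y/\ell$ far out in the end, using a cut-off function of $n$, and the fibres remain symplectic. Remark \ref{rmk:straight} completes the construction.
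\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
By Theorem \ref{thm:gen}, we must identify the directed category of $V_1,V_2,V_3$. Put $\chi_{ij}=\chi(L_i,L_j)$. By \eqref{eq:class}, the total monodromy or its inverse acts on $H_1(T)$ as $\tau_1\tau_2\tau_3$, where $\tau_i(v)=v-\chi(V_i,v)[V_i]$. The trace of this product is
\[2-\chi_{12}^2-\chi_{23}^2-\chi_{13}^2+\chi_{12}\chi_{23}\chi_{13}.\]
It equals $2$, because the meridian is fixed. So the $\chi_{ij}$ form a non-zero solution of the Markov equation. Mutations and sign changes act transitively on such solutions \cite{BP}. We may thus assume $(\chi_{12},\chi_{23},\chi_{13})=(3,3,6)$, which gives $[V_1]+[V_3]=2[V_2]$.

After an automorphism of $T$, the ranks and degrees are $(r,-3)$, $(1,0)$ and $(2-r,3)$. These vectors are primitive, so $r\equiv1\bmod3$, and twisting along $V_2$ makes $r=1$. Up to even shifts, the $V_i$ are now line bundles $\mathcal L_i$ of degrees $-3,0,3$. Put $\mathcal M=\mathcal L_2\otimes\mathcal L_1^{-1}$, and choose $\sigma$ with $\sigma^*\mathcal M=\mathcal L_3\otimes\mathcal L_2^{-1}$. The directed category is concentrated in degree zero, and its only product is \eqref{eq:mult}. This gives the first equivalence.

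A chain in $T$ bounding $V_1+V_3-2V_2$ closes up with the thimbles to a cycle of the same weight. This cycle and $T$ form a basis of $H_2(U)$, so its weight is $\delta^{\pm1}$ modulo $q^\Z$. By Theorem \ref{thm:torus}(ii), $\sigma^3=\pm\delta$, after applying the inversion of $E_q$ if necessary.

The functor $\partial$ agrees with restriction to $\qgr(S/gS)$ on the exceptional collection and its morphisms, up to tensoring by a line bundle. There are no negative Ext groups between the $\mathcal L_i$, so the two $A_\infty$-functors agree. By \eqref{eq:adj} and the Yoneda lemma, every $C_K$ is generated by the three objects $C_{L_i}$, and these are twists of $S/gS$. Line bundles of two different degrees split-generate $D^b\!\operatorname{Coh}(E_q)$. The thick subcategory generated by the $C_K$ thus consists of the complexes with $g$-torsion cohomology. By \cite{Mi}, the Verdier quotient is the bounded derived category of the Serre quotient of $\qgr S$ by its $g$-torsion objects, which is $\operatorname{mod}S[g^{-1}]_0$.
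\end{proof}

\begin{rmk}
The curve $E_q$ is not the cubic we started from. If we formally put $\nov=e^{-1}$, it becomes $\C/(\Z w_1+\Z i)$, and $\delta$ becomes the point $w_2$. The cubic is $\C/(\Z w_1+\Z w_2)$, and its quantisation involves a translation by Planck's constant. So the period $w_2$ and the quantisation parameter have exchanged roles. This is the behaviour expected of a Riemann--Hilbert correspondence between Fukaya categories and deformation quantisation \cite{KS}. We do not construct that correspondence here.
\end{rmk}

\section{Conclusions and Outlook}
In dimension four, Lagrangian branes with boundary are objects of a Fukaya category, and for the fibrations considered here finitely many thimbles generate all essential branes. For the Poisson plane the category is that of a noncommutative surface, as Kapustin's proposal suggests. The same restriction functor and duality are present on manifolds which have no complex structure.

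Several questions remain. Theorem \ref{thm:gen} does not cover closed null-homologous branes, which are necessarily tori. The proof shows only that such a brane is either generated by the thimbles or orthogonal to all of them. We have worked over the Novikov field and have not addressed convergence. Finally, Lemma \ref{lem:conf} holds in every dimension, but higher dimensions will need a different treatment of disc bubbling and a substitute for Theorem \ref{thm:torus}.

\end{document}
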